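# A certified cluster criterion for Anderson localization with off-diagonal disorder

Claude

*Autonomous unpublished manuscript*

## Abstract

We construct a cluster method for the mobility edges of the binary alloy of Blackman, Esterling and Berk, in which both site energies and hopping amplitudes depend on the atomic species. The method comes with two guarantees in every dimension $d\ge2$. Above a fixed cluster size, every energy that it declares localized is dynamically localized in the infinite alloy. Conversely, the part of any compact subset of the localized phase that it misses has a measure that decays faster than every power of the cluster size. We apply the criterion to prove localization at the outer band edges, at both edges of the split-band gap, and beyond the virtual-crystal band edge at weak disorder. The treatment is entirely analytical.

## I. INTRODUCTION

Substituting one atom for another in a crystal changes the potential on that site and the overlap with its neighbors. Both kinds of randomness can localize electrons [1]. The standard model containing both is the binary alloy of Blackman, Esterling and Berk (BEB) [2]. A basic problem for this model is to find the mobility edges that bound its localized states.

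Typical medium theory [3] and its cluster extension, the typical medium dynamical cluster approximation (TMDCA) [4], identify localized states by a vanishing geometrically averaged density of states. Terletska *et al.* [5] extended the TMDCA to the BEB alloy and obtained a phase diagram close to transfer matrix data. Multiband and real-space versions followed [6–8]. The support for these methods is numerical. They give no guarantee that an energy declared localized is localized, or that the computed phase diagram converges to the true one.

Finite-volume criteria with such guarantees exist for random potentials with a regular distribution [9,10]. Localization is also known for continuously distributed hoppings [11]. Two-valued disorder is harder, because there is no continuous variable over which to average a resonance. Band-edge localization for a two-valued potential was proved in the continuum by Bourgain and Kenig [12]. On the lattice it was proved by Ding and Smart for $d=2$ [13], by Li and Zhang for $d=3$ [14], and recently by Li, Liu and Zhang for all $d\ge2$ [15].

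These lattice proofs use constant hopping, so that a substitution is a rank-one perturbation of definite sign. In the BEB alloy a substitution changes $2d$ bonds, and the perturbation is in general of rank two and indefinite. To our knowledge, no localization theorem covers this model in $d\ge2$.

In this work we give a cluster criterion for the BEB alloy and prove that it is both sound and asymptotically complete. The key observation is that a substitution acts as a rank-one perturbation, at fixed energy, when all neighbors of the site belong to one species. We show that no solution of the Schrödinger equation can avoid such sites. We then use them to remove resonances one at a time.

The proof builds on multiscale analysis [16], on the free sites and the elimination of the energy of Refs. [12,17], and on the cone property of Ref. [14]. The stepwise reduction of the number of resonant states has precedents in the work of Imbrie [18] and of Liu, Shi and Zhang [19]. Revealing the disorder successively, with estimates uniform in the boundary data, follows the approach of Refs. [13,15].

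Section II defines the criterion and derives the estimates behind it. Section III A proves the two guarantees, and Sec. III B applies them to the phase diagram. Section IV summarizes the results and their limits.

## II. FORMALISM

### A. Cluster criterion for off-diagonal disorder

The sites of $\mathbb Z^d$, $d\ge2$, carry independent species $s_x\in\{A,B\}$, with concentrations $c_A,c_B>0$. The Hamiltonian is

$$
(Hv)(x)=V_{s_x}v(x)+\sum_{y\sim x}t_{s_xs_y}\,v(y), \tag{1}
$$

where $t_{AA}$, $t_{BB}$ and $t_{AB}=t_{BA}$ are positive. The overall sign of the hopping is immaterial on this bipartite lattice. We exclude the clean case, in which $V_A=V_B$ and all hoppings coincide.

We write $\langle\cdot\rangle$ for the disorder average, $(u,v)$ for the scalar product and $|x|$ for the maximum norm. The cube of radius $r$ about $x$ is $Q_r(x)$, with $Q_r=Q_r(0)$, and $H_Q$ is the restriction of $H$ to $Q$. Energies lie in a fixed bounded open interval containing the spectra of all configurations. Constants $c,C>0$, and the meaning of "large" in Sec. II, depend only on $d$, $c_A$, upper and lower bounds on the hoppings, and bounds on $|V_A|$, $|V_B|$ and $|E|$.

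The *localized phase* $\Sigma_{\rm loc}$ consists of the energies having an open neighborhood $I$ such that

$$
\langle \mathcal Q_I(x)\rangle\le C_{q,I}(1+|x|)^{-q}\quad\text{for all }q,\qquad
\mathcal Q_I(x)=\sup_{|f|\le1}\big|(\delta_x,f(H)1_I(H)\delta_0)\big|. \tag{2}
$$

This is strong dynamical localization. Spectral gaps are included in $\Sigma_{\rm loc}$.

A *solution on* $Q_r(x)$ is a real function on that cube satisfying $(H-E)v=0$ on $Q_{r-1}(x)$. No boundary condition is imposed. For the cluster $Q_L$, with $N_c=(2L+1)^d$ sites, let $\tau_L$ be the largest fraction of its weight that a solution can place at the center:

$$
\tau_L(E)=\max_{v\neq0\ \text{solution on }Q_L}\frac{|v(0)|^2}{\|v\|_2^2}
=\min_{g\in\ell^2(Q_{L-1})}\|(H-E)g-\delta_0\|_2^2 . \tag{3}
$$

The two forms agree because the solutions are the orthogonal complement of the range of $M=(H-E):\ell^2(Q_{L-1})\to\ell^2(Q_L)$. The map $M$ is injective by the cone property stated below. Hence

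$$
\tau_L=1-[M(M^TM)^{-1}M^T]_{00}
$$

is continuous in $E$. Its average is a finite sum over cluster configurations.

This quantity controls the order parameter of typical medium theory. Let $\rho_{xy}=-\pi^{-1}\operatorname{Im}(E+i0-H)^{-1}_{xy}$, which exists almost surely for almost every $E$. The matrix $\rho$ is positive semidefinite, and its column $\rho_{x0}$ solves the Schrödinger equation. Inserting this column in Eq. (3) and using $\rho_{x0}^2\le\rho_{xx}\rho_{00}$ gives $\rho_{00}\le\tau_L\sum_{x\in Q_L}\rho_{xx}$. By Jensen's inequality,

$$
\rho_{\rm typ}(E)\equiv e^{\langle\ln\rho_{00}\rangle}\le N_c\,\langle\rho_{00}\rangle\,e^{\langle\ln\tau_L(E)\rangle}. \tag{4}
$$

Thus every cluster gives an upper bound on the exact typical density of states, with no broadening.

The scattering contrast of the two species in surroundings of type $\gamma\in\{A,B\}$ is

$$
\kappa_\gamma(E)=t_{B\gamma}^2(E-V_A)-t_{A\gamma}^2(E-V_B),\qquad \kappa=\max_\gamma|\kappa_\gamma| . \tag{5}
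$$

We call $E$ *exceptional* if $\kappa(E)=0$. There is at most one such energy. Either $E=V_A=V_B$, or $t_{AB}^2=t_{AA}t_{BB}$ and $(E-V_A)/t_{AA}=(E-V_B)/t_{BB}$. In the second case, which is Shiba's multiplicative model [20], rescaling $v(x)$ by $\sqrt{t_{s_xs_x}}$ removes the disorder from the equation altogether.

We fix the exponents

$$
a=3d+8,\qquad N=4a,\qquad \epsilon=\frac1{4N},\qquad p=4ad,\qquad p_0=\frac2\epsilon\,(p+d+1).
$$

The energies *certified* by the cluster $Q_L$ form the open set

$$
\mathcal L_L=\{E:\ \langle\tau_L(E)\rangle<L^{-p_0},\ \ \kappa(E)>e^{-L}\}. \tag{6}
$$

Two limits serve as checks. Inside the band of a clean crystal, a Bloch wave gives $\tau_L\ge1/N_c$. Where $\rho_{\rm typ}>0$, Eq. (4) shows that $N_c\langle\tau_L\rangle$ stays bounded away from zero. In both cases the test fails for large $L$, as it should.

### B. Substitution at a free site

We use three elementary facts.

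*Cone property.* Let $e$ be a coordinate vector of either sign. If $(H-E)v=0$ at $x+e$, then $|v(x)|\le C|v(z)|$, where $z$ is $x+e$ or one of its neighbors other than $x$. Such a *cone step* advances by one or two along $e$ and by at most one sideways.

*Sources.* The equation at $x$ determines $v(x+e)$. Solving layer by layer from zero data gives, for every $f$ on $Q_{\ell-1}(x)$, a function $v_1$ on $Q_\ell(x)$ with $(H-E)v_1=f$ and $\|v_1\|_\infty\le e^{C\ell}\|f\|_\infty$.

*Substitution.* Call $x$ *$\gamma$-free* if all its neighbors are of species $\gamma$. Let $H$ and $H'$ differ only in the species at such a site. Suppose that $(H-E)u$ and $(H'-E)u'$ vanish at $x$. Then

$$
|(u,(H'-H)u')|=\frac{|\kappa_\gamma(E)|}{t_{A\gamma}t_{B\gamma}}\,|u(x)u'(x)|,\qquad
\|(H'-H)u'\|_\infty\le C|u'(x)|. \tag{7}
$$

To see this, let $x$ be $A$ in $H$ and $B$ in $H'$. The sums of $u$ and $u'$ over the neighbors of $x$ are

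$$
\phi=(E-V_A)u(x)/t_{A\gamma},\qquad \phi'=(E-V_B)u'(x)/t_{B\gamma}.
$$

Insert these in

$$
(u,(H'-H)u')=(V_B-V_A)u(x)u'(x)+(t_{B\gamma}-t_{A\gamma})[u(x)\phi'+u'(x)\phi].
$$

This gives the identity. The bound follows from $|\phi'|\le C|u'(x)|$.

Equation (7) is useful only if solutions are not negligible on free sites. Fix $E$ and $\gamma$. We call $z$ *observed* if every solution on $Q_\ell(z)$ satisfies

$$
|v(z)|\le e^{\ell^2}\max\{|v(x)|:\ x\in Q_{\ell-1}(z)\text{ is }\gamma\text{-free}\}, \tag{8}
$$

with the empty maximum equal to zero.

**Lemma 1.** For large $\ell$, a site is observed with probability at least $1-e^{-c\ell}$.

*Proof.* Take $z=0$, write $x=(x_1,x_\perp)$, and put $J=\lfloor\ell/8\rfloor$. For $0\le j\le J$ define $h_j=4(J-j)$ and

$$
T_j=\{x:\ x_1\in\{-h_j-1,-h_j\},\ |x_\perp|\le h_j\}.
$$

The equation expresses $v|_{T_{j+1}}$ as $M_j(v|_{T_j})$. The linear map $M_j$ has maximum norm at most $C$ and depends only on the species with $x_1\le-h_{j+1}$.

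Let $\mathcal K$ be the set of solutions with $|v|\le1$ on all $\gamma$-free sites of $Q_{\ell-1}$. We construct subspaces $U_j\subset\mathbb R^{T_j}$, determined by the species with $x_1\le-h_j$, such that

$$
\operatorname{dist}_\infty(v|_{T_j},U_j)\le D_j\equiv(C\ell^d)^j\qquad\text{for all }v\in\mathcal K .
$$

Start with $U_0=\mathbb R^{T_0}$.

Given $U_j$ of dimension $n\le\ell^d$, choose sites $y_1,\dots,y_n\in T_j$ that maximize the modulus of the corresponding minor of a basis. By Cramer's rule, $U_j$ has a basis with $\varphi_i(y_l)=\delta_{il}$ and $\|\varphi_i\|_\infty\le1$.

*Mark* the index $i$ if all sites with $-h_j<x_1\le-h_j+4$ and $|x_\perp-y_{i\perp}|\le4$ are of species $\gamma$. These sites have not been revealed, so each index is marked with conditional probability at least $c$. If $i$ is marked, at most three cone steps lead from $y_i$ to a $\gamma$-free site. Hence $|v(y_i)|\le C$ for $v\in\mathcal K$.

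Approximate $v|_{T_j}$ by $\varphi=\sum_i\varphi(y_i)\varphi_i\in U_j$ to accuracy $D_j$. The marked coefficients are at most $C+D_j$. We may therefore take

$$
U_{j+1}=M_j\operatorname{span}\{\varphi_i:\ i\text{ unmarked}\}.
$$

It follows that $\langle\dim U_{j+1}\rangle\le(1-c)\langle\dim U_j\rangle$. Thus $U_J=\{0\}$ except with probability $\ell^d(1-c)^J$. In that case $|v(0)|\le D_J\le e^{\ell^2}$ on $\mathcal K$, and Eq. (8) follows by homogeneity. ∎

### C. Removal of resonances

Let $0<m\le1$. A site $x$ is *$(\ell,m)$-good* if every solution on $Q_\ell(x)$ satisfies

$$
|v(x)|\le\tfrac12\,\mathcal M_x(v),\qquad \mathcal M_x(v)=\max_{y\in Q_\ell(x)}e^{-m|x-y|}|v(y)| .
$$

Otherwise it is *bad*. Being good or observed depends only on the species in $Q_\ell(x)$. At a good site, subtracting the particular solution $v_1$ shows that $(H-E)v=f$ implies

$$
|v(x)|\le\tfrac12\mathcal M_x(v)+e^{C\ell}\|f\|_\infty . \tag{9}
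$$

**Lemma 2.** Suppose $|v(x)|\le\frac34\mathcal M_x(v)+\beta$ on a finite set $\mathcal D$, where $\beta\ge0$. Let $\Phi\ge4\beta$ satisfy $\Phi(y)\le e^{m|x-y|}\Phi(x)$ for all $x,y$. If $|v|\le\Phi$ at the sites outside $\mathcal D$ within distance $\ell$ of $\mathcal D$, then $|v|\le\Phi$ on $\mathcal D$.

*Proof.* By adding an arbitrarily small constant we may assume $\Phi>0$. Let $\mu$ be the maximum of $|v|/\Phi$ within distance $\ell$ of $\mathcal D$. If $\mu>1$, it is attained in $\mathcal D$. There the hypothesis gives $\mu\le\frac34\mu+\frac14$, a contradiction. ∎

Let $[v]_r$ be the $\ell^2$ norm of $v$ on the shell $r-\ell<|x|\le r+\ell$. Suppose that all sites with $r'<|x|\le r''$ are good and that $(H-E)v=f$. Lemma 2 gives, at these sites,

$$
|v(x)|\le e^{-m(|x|-r')}[v]_{r'}+e^{-m(r''-|x|)}[v]_{r''}+e^{C\ell}\|f\|_\infty . \tag{10}
$$

All radii in this subsection and the next are at most $2\ell^a$. Summing Eq. (10) over a shell therefore costs only a factor $e^{C\ell}$.

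A group of bad sites may support solutions that decay outward. The next lemma shows that the disorder in a surrounding good region removes all of them. Set

$$
w=\ell^2,\qquad W=\ell^3,\qquad K=\ell^{3d+3},\qquad r_k=r_0+kW .
$$

**Lemma 3.** Let $\ell$ be large, $\ell^{-\epsilon}\le m\le1$, $|\kappa_\gamma(E)|\ge e^{-\ell}$ and $\ell\le r_0\le\ell^a$. Let $G_k$ be the event that $Q_{r_0}$ contains at most $\ell^{d+1}$ bad sites and that all sites with $r_0<|x|\le r_k+w$ are good and observed. Outside an event of probability at most $\ell^{d+1}e^{-\ell}$, the event $G_K$ implies

$$
[v]_{r_K}\le[v]_{r_K+w}\qquad\text{for every solution on }Q_{r_K+w+\ell}.
$$

*Proof.* Put $R_k=r_k+w+\ell$, and let $\mathcal S_k$ be the space of solutions on $Q_{R_k}$. Define

$$
X_k(v)=[v]_{r_k},\qquad Y_k(v)=[v]_{r_k+w},\qquad q_k=X_k^2-Y_k^2 .
$$

Let $n_k$ be the number of positive eigenvalues of the quadratic form $q_k$ on $\mathcal S_k$. Both $n_k$ and $G_k$ are determined by the species in $Q_{R_k}$. We must show that $n_K=0$. Write $\delta=e^{-\ell^{3/2}}$ and $\vartheta=e^{-\ell^{5/2}}$.

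*Step 1: the initial count.* Assume $G_0$, and let $v\in\mathcal S_0$ vanish at the bad sites of $Q_{r_0}$. Apply Lemma 2 on the good sites of $Q_{r_0+w}$ with $\Phi(x)=e^{-m(r_0+w-|x|)}Y_0(v)$. This gives $X_0\le\delta Y_0$. So $q_0\le0$ on a subspace of codimension at most $\ell^{d+1}$, and $n_0\le\ell^{d+1}$.

*Step 2: the count cannot increase.* Assume $G_{k+1}$, and let $v\in\mathcal S_{k+1}$ have $q_{k+1}(v)>0$. Two applications of Eq. (10) give

$$
X_{k+1}\le e^{C\ell}(e^{-mW}X_k+e^{-mw}Y_{k+1}),\qquad
Y_k\le e^{C\ell}(e^{-mw}X_k+X_{k+1}).
$$

Since $Y_{k+1}<X_{k+1}$, we obtain

$$
0<X_{k+1}(v)\le\vartheta X_k(v),\qquad Y_k(v)\le\delta X_k(v). \tag{11}
$$

Restriction thus maps every positive subspace of $q_{k+1}$ injectively to a positive subspace of $q_k$. Hence $n_{k+1}\le n_k$.

*Step 3: locating a resonant solution.* Fix the species in $Q_{R_k}$, with $G_k$ satisfied and $n_k=n\ge1$. Let $F$ be the set of configurations $\sigma$ of $Q_{R_{k+1}}\setminus Q_{R_k}$ for which $G_{k+1}$ holds and $n_{k+1}=n$. We will show that

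$$
\mathbb P(F)\le1-\ell^{-2d-1}. \tag{12}
$$

We may assume that $F$ is nonempty.

Fix a subspace $\mathcal N\subset\mathcal S_k$ of codimension $n$ on which $q_k\le0$, and a vector $\xi\in\mathcal S_k\setminus\mathcal N$. Neither depends on $\sigma$. For $\sigma\in F$, an $n$-dimensional positive subspace of $q_{k+1}$ restricts to a complement of $\mathcal N$, by Step 2. It therefore contains a solution $u^\sigma$ whose restriction lies in $\xi+\mathcal N$. This solution obeys Eq. (11).

Fix $\sigma_0\in F$ and scale $\xi$ so that $X_k(u^{\sigma_0})=1$. The difference $u^\sigma-u^{\sigma_0}$ restricts to an element of $\mathcal N$, so

$$
X_k(u^\sigma-u^{\sigma_0})\le Y_k(u^\sigma-u^{\sigma_0})\le\delta\,[X_k(u^\sigma)+1].
$$

Hence $X_k(u^\sigma)\le2$ and $X_k(u^\sigma-u^{\sigma_0})\le3\delta$. Let $y$ maximize $|u^{\sigma_0}|$ on the shell at $r_k$. Then $|u^\sigma(y)|\ge e^{-\ell}$ for every $\sigma\in F$, with $y$ independent of $\sigma$.

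Choose $e$ with $y\cdot e=|y|$. At most $3w$ cone steps lead from $y$ to a site $z$ with $|z|\in\{r_k+2w,\,r_k+2w+1\}$ and $|u^\sigma(z)|\ge e^{-Cw}$. The site $z$ is observed. By Eq. (8) there is a $\gamma$-free site $x=x(\sigma)$ with

$$
|u^\sigma(x)|\ge e^{-Cw},\qquad |x-y|\le4w,\qquad R_k<|x|<r_{k+1}-1 . \tag{13}
$$

*Step 4: one substitution leaves $F$.* Let $\sigma'$ be $\sigma$ with the species at $x$ changed. Suppose that $\sigma'\in F$. Write $u=u^\sigma$ and $u'=u^{\sigma'}$, with Hamiltonians $H$ and $H'$.

The sum of $u'Hu-uHu'$ over $Q_{r_{k+1}}$ equals $(u,(H'-H)u')$. By Green's identity it is also a sum over boundary bonds, which is bounded by

$$
CX_{k+1}(u)X_{k+1}(u')\le C\vartheta^2 .
$$

Equations (7) and (13) then give $|u'(x)|\le Ce^{\ell+Cw}\vartheta^2\le\vartheta$.

The difference $v=u-u'$ satisfies $(H-E)v=(H'-H)u'$. This source is at most $C\vartheta$, by Eq. (7). Moreover $X_{k+1}(v)\le4\vartheta$, and $v$ restricts to an element of $\mathcal N$. Equation (10) gives

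$$
X_k(v)\le Y_k(v)\le\delta X_k(v)+e^{C\ell}\vartheta ,
$$

so $X_k(v)\le e^{C\ell}\vartheta$. Applying Eq. (10) at $x$ gives $|v(x)|\le e^{C\ell}\vartheta$, and therefore $|u(x)|\le e^{C\ell}\vartheta$. This contradicts Eq. (13), because $\ell^{5/2}\gg w$.

Thus $\sigma\mapsto\sigma'$ maps $F$ into its complement. The map is at most $(8w+1)^d$-to-one and changes probabilities by a bounded factor. Hence $\mathbb P(F)\le Cw^d[1-\mathbb P(F)]$, which proves Eq. (12).

*Step 5: iteration.* Divide the $K$ rounds into $\ell^{d+1}$ blocks of $\ell^{2d+2}$ consecutive rounds. If $G_K$ holds and $n_K\ge1$, Steps 1 and 2 show that $n_k$ is constant and positive throughout some block. Successive conditioning in Eq. (12) bounds the probability of this, for a given block, by

$$
(1-\ell^{-2d-1})^{\ell^{2d+2}}\le e^{-\ell}.
$$

Summing over the blocks completes the proof. ∎

### D. Passage to larger clusters

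**Lemma 4.** Let $\ell$ be large, $\ell^{-\epsilon}\le m\le1$ and $\kappa(E)\ge e^{-\ell}$. Suppose that a site is $(\ell,m)$-bad with probability $P\le\ell^{-p}$. Put $\ell'=\ell^a$ and $m'=m(1-\ell^{-\epsilon})$. Then a site is $(\ell',m')$-bad with probability at most $P^{2a}+e^{-\sqrt\ell}$.

*Proof.* Choose $\gamma$ with $|\kappa_\gamma|=\kappa$. For $0\le j<N$ consider the annuli $b_j<|x|\le b_j'$, where

$$
b_j=\lceil\ell^{3d+7+4\epsilon j}\rceil,\qquad b_j'=\lfloor b_j\ell^{3\epsilon}\rfloor .
$$

They lie in $Q_{\ell'-\ell}$ and are separated by more than $4\ell$. We discard three events.

1. The cube $Q_{\ell'}$ contains $N$ bad sites at mutual distances greater than $2\ell$. By independence, this has probability at most $(|Q_{\ell'}|P)^N\le P^{N/2}=P^{2a}$.
2. Some site of $Q_{\ell'}$ is not observed.
3. The excluded event of Lemma 3 occurs for some $r_0=b_j$.

The last two have total probability at most $e^{-\sqrt\ell}$.

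The bad sites are now covered by $N-1$ cubes of radius $2\ell$. There are at most $\ell^{d+1}$ of them, and some annulus $j$ contains none. Lemma 3 applies with $r_0=b_j$, and $r_K+w\le2b_j$.

For a solution $v$ on $Q_{\ell'}$, Lemma 3 and Eq. (10) give

$$
[v]_{r_K}\le[v]_{r_K+w}\le\delta\,[v]_{r_K}+e^{Cb_j-mb_j'}\max_{Q_{b_j'+\ell}}|v| .
$$

Cone steps from the origin give $|v(0)|\le e^{Cb_j}[v]_{r_K}$. Finally, $(m-m')b_j'\ge\frac12\ell^\epsilon b_j\gg Cb_j$. Therefore

$$
|v(0)|\le\tfrac12e^{-m'(b_j'+\ell)}\max_{Q_{b_j'+\ell}}|v| ,
$$

and the origin is $(\ell',m')$-good. ∎

Now let $E\in\mathcal L_L$ with $L$ large, and set $\ell_0=L^{2/\epsilon}$ and $m_0=L^{-2}=\ell_0^{-\epsilon}$. By Markov's inequality, $\tau_L\le1/(4N_c)$ for all clusters $Q_L(x)\subset Q_{\ell_0}$, except with probability

$$
4N_c|Q_{\ell_0}|L^{-p_0}\le\ell_0^{-p}.
$$

In each such cluster, a solution is at most half as large at the center as at its maximum. Iterating this bound gives

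$$
|v(0)|\le2^{-\ell_0/L}\max_{Q_{\ell_0}}|v|\le\tfrac12e^{-m_0\ell_0}\max_{Q_{\ell_0}}|v| .
$$

So the origin is $(\ell_0,m_0)$-good.

Lemma 4 can now be iterated with $\ell_{k+1}=\ell_k^a$. The rates satisfy $m_k\ge m_*\equiv m_0/2$ and $m_k\ge\ell_k^{-\epsilon}$. The probabilities satisfy $P_{k+1}\le P_k^{2a}+e^{-\sqrt{\ell_k}}$, which preserves $P_k\le\ell_k^{-p}$.

This recursion also improves any eventual bound $P_k\le\ell_k^{-q}$ to $P_k\le\ell_k^{-3q/2}$. Consequently, for every $q$ and all sufficiently large $k$,

$$
\sup_{E\in\mathcal L_L}\mathbb P\big(0\text{ is }(\ell_k,m_*)\text{-bad}\big)\le\ell_k^{-q}. \tag{14}
$$

## III. RESULTS AND DISCUSSION

### A. Validity and convergence of the certified phase diagram

**Theorem 1.** There is an $L_0$ such that the following statements hold.

**(a)** For $L\ge L_0$, we have $\mathcal L_L\subset\Sigma_{\rm loc}$. Almost surely the spectrum in $\mathcal L_L$ is pure point, with exponentially decaying eigenfunctions. In particular, $\rho_{\rm typ}=0$ almost everywhere in $\mathcal L_L$.

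**(b)** For every compact $J\subset\Sigma_{\rm loc}$ and every $q$, the Lebesgue measure of $J\setminus\mathcal L_L$ is at most $C_{q,J}L^{-q}$.

*Proof of (a).* Let $I\subset\mathcal L_L$ be a compact interval, and put $\zeta=1/(10a)$. We first prove the following alternative.

For every $q$ and all large $D$, outside an event of probability $D^{-q}$, every real solution of $Hu=Eu$ on $\mathbb Z^d$ with $E\in I$ satisfies

$$
|u(0)|\le e^{-D^\zeta}u_{\max}\qquad\text{or}\qquad
\max_{D\le|x|\le2D}|u(x)|\le2e^{-m_*D/2}u_{\max}, \tag{15}
$$

where $u_{\max}=\max_{Q_{3D}}|u|$.

Choose $\ell=\ell_k$ with $\ell^{10}\le D<\ell^{10a}$, and let "good" mean $(\ell,m_*)$-good. Suppose $x$ is good at an energy $E'$ with $|E-E'|\le e^{-\ell^2}$. Equation (9), with $f=(E-E')u$, gives $|u(x)|\le\frac34\mathcal M_x(u)$. Lemma 2 therefore applies to $u$ at such sites.

Take a grid in $I$ of spacing $e^{-\ell^2}$. At each grid energy, the probability that $Q_{D/4}$ contains $\ell^3$ bad sites at mutual distances greater than $2\ell$ is at most $e^{-\ell^3}$, by Eq. (14). We discard this event for all grid energies.

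For the grid energy nearest to $E$, there is then an annulus $r-\ell^6<|x|\le r+\ell^6$ in $Q_{D/4}$ with no bad site. Lemma 2 gives $|u|\le2e^{-m_*(\ell^6-1)}u_{\max}$ on $|x|=r+1$.

If the first alternative in Eq. (15) fails, then $|u(0)|>e^{-\ell}u_{\max}$. Using $1_{Q_r}u$ as a trial vector shows that $E$ is within $e^{-\ell^2}$ of an eigenvalue of $H_{Q_r}$.

Collect the eigenvalues of all $H_{Q_r}$ with $r\le D/4$, and replace each by the nearest point of $I$. This gives at most $D^{d+1}$ energies, determined by the species in $Q_{D/4}$. Those species are independent of the cubes $Q_\ell(x)$ with $|x|>D/2$.

By Eq. (14), all sites with $D/2<|x|\le5D/2$ are good at all these energies, except with a probability smaller than any power of $1/D$. Lemma 2 on this annulus gives the second alternative. This proves Eq. (15).

By the Borel–Cantelli lemma, Eq. (15) holds almost surely for all large $D=2^n$, about every lattice site as origin. Hence every polynomially bounded solution with $E\in I$ decays exponentially. For a bounded self-adjoint nearest-neighbor operator, almost every energy with respect to the spectral measure has a nonzero polynomially bounded solution [21]. The spectrum in $I$ is therefore pure point.

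Let $u_j$ be a real orthonormal eigenbasis for $I$, and take $D=|x|$. When Eq. (15) holds,

$$
\mathcal Q_I(x)\le\sum_j|u_j(0)u_j(x)|\le2e^{-D^\zeta}\sum_j\sum_{y\in Q_{3D}}u_j(y)^2\le2|Q_{3D}|e^{-D^\zeta}.
$$

Since $\mathcal Q_I\le1$ always, Eq. (2) follows.

*Proof of (b).* By compactness we may assume that $J$ lies in an open interval $I$ on which Eq. (2) holds. For $0<\eta\le1$, put $\psi=(H-E-i\eta)^{-1}\delta_0$ and use $g=1_{Q_{L-1}}\psi$ in Eq. (3). This gives

$$
\tau_L(E)\le2\eta^2\|\psi\|_2^2+C\sum_{L-1\le|x|\le L}|\psi(x)|^2 .
$$

By the spectral theorem, the integral of the first term over $E$ is at most $2\pi\eta$.

Choose a smooth function $0\le\chi\le1$, supported in $I$ and equal to one near $J$. The part of $\psi(x)$ containing $\chi(H)$ is at most $\mathcal Q_I(x)/\eta$.

The remaining part is a matrix element of a function of $H$ whose derivatives are bounded uniformly in $E\in J$ and $\eta$. Polynomials of degree less than $|x|$ do not contribute to this matrix element. Jackson's approximation theorem therefore bounds it by $C_q|x|^{-q}$.

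Taking $\eta=L^{-q/3}$, we obtain

$$
\int_J\langle\tau_L(E)\rangle\,dE\le2\pi\eta+C_{q,J}\,\eta^{-2}L^{d-q}\le C'_{q,J}L^{d-q/3}.
$$

Since $q$ is arbitrary, Markov's inequality controls the set where $\langle\tau_L\rangle\ge L^{-p_0}$. The set where $\kappa\le e^{-L}$ has measure $O(e^{-L})$, because at least one $\kappa_\gamma$ is a nonzero affine function of $E$. ∎

Theorem 1 shows that $\bigcup_{L\ge L_0}\mathcal L_L$ is an open subset of full measure in the localized phase. The two sets have the same closure, so they determine the same boundary between localized and nonlocalized energy intervals. At every nonexceptional energy outside $\Sigma_{\rm loc}$, including a mobility edge, one has $\langle\tau_L\rangle\ge L^{-p_0}$ for all large $L$.

### B. Localized regions for diagonal and off-diagonal disorder

We now verify the criterion analytically in three parts of the phase diagram.

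**Theorem 2.**

**(a)** If the upper or lower edge of the spectrum is not exceptional, a neighborhood of it is contained in $\Sigma_{\rm loc}$.

**(b)** Put $E_1=V_B+2d\,t_{BB}$ and $E_2=V_A-2d\,t_{AA}$. There is a $\Delta>0$, depending only on the quantities listed after Eq. (1), such that every $E$ with $E_1-\Delta\le E\le E_2+\Delta$ belongs to $\Sigma_{\rm loc}$. If $E_1<E_2$, then $(E_1,E_2)$ is a spectral gap and both its endpoints belong to the spectrum.

**(c)** Let $t_{\alpha\beta}=t+O(\lambda)$ and $V_\alpha=O(\lambda)$, with $t>0$ fixed. Let $\bar E=\langle V\rangle+2d\langle t_{s_xs_y}\rangle$ be the upper band edge of the virtual crystal, and let $0<\nu<d/(d+4)$. For small $\lambda$, every $E\ge\bar E+\lambda^{1+\nu}$ with $\kappa(E)>e^{-1/\lambda}$ belongs to $\Sigma_{\rm loc}$. The analogous statement holds at the lower edge.

In each case the spectrum is pure point with exponentially decaying eigenfunctions.

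*Proof.* Suppose that

$$
\operatorname{dist}(E,\operatorname{spec}H_{Q_L})\ge L^{-1/4}. \tag{16}
$$

Let $R$ bound $\|H-E\|$, and define $\Pi(h)=[1-(h-E)^2/R^2]^{\lfloor L/2\rfloor}$. Then $\delta_0-\Pi(H)\delta_0=(H-E)g$, with $g$ supported in $Q_{L-1}$. Also $\Pi(H)\delta_0=\Pi(H_{Q_L})\delta_0$. Equation (3) gives $\tau_L\le e^{-c\sqrt L}$.

Since $\tau_L\le1$, it suffices to prove Eq. (16) with a failure probability smaller than any power of $1/L$, and to check that $\kappa>e^{-L}$. Multiplication by $(-1)^{x_1+\dots+x_d}$, together with $V\to-V$, interchanges upper and lower edges.

*(a)* Every finite pattern occurs almost surely. The upper edge $E_+$ therefore satisfies $H\le E_+$ for all configurations. In particular, $e_\alpha\equiv E_+-V_\alpha>0$ for both species.

Choose $\gamma$ with $\kappa_\gamma(E_+)\ne0$. Label the two species $\alpha,\beta$ so that $t_{\beta\gamma}^2/e_\beta>t_{\alpha\gamma}^2/e_\alpha$. Let $O$ be the set of $\gamma$-free sites of species $\alpha$ in $(3\mathbb Z)^d\cap Q_L$.

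For $v$ supported in $Q_L$, put $\phi_x=\sum_{y\sim x}v(y)$. At each $x\in O$, change the species to $\beta$ and replace $v(x)$ by $t_{\beta\gamma}\phi_x/e_\beta$. Call the results $H^*$ and $v^*$. Completing the squares gives

$$
(v,(E_+-H)v)=(v^*,(E_+-H^*)v^*)+\sum_{x\in O}\left[e_\alpha\Big(v(x)-\frac{t_{\alpha\gamma}\phi_x}{e_\alpha}\Big)^2+\Big(\frac{t_{\beta\gamma}^2}{e_\beta}-\frac{t_{\alpha\gamma}^2}{e_\alpha}\Big)\phi_x^2\right].
$$

The first term on the right is nonnegative. The sum is at least $c'\sum_{x\in O}v(x)^2$, where $c'>0$ is independent of $L$.

Take $v$ to be the normalized top eigenvector of $H_{Q_L}$. It is positive by the Perron–Frobenius theorem, and its eigenvalue equation gives $v(x)\le Cv(y)$ for neighboring sites of $Q_L$.

Let $k=\lceil(\ln L)^{2/3}\rceil$. Every site of $Q_L$ is within distance $k$ of $O$, except with probability $N_ce^{-ck^d}$. For $d\ge2$ this is smaller than any power of $1/L$. On the complementary event, $\sum_Ov^2\ge e^{-Ck}$.

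Thus $H_{Q_L}\le E_+-c'e^{-Ck}\le E_+-2L^{-1/4}$ for large $L$. Equation (16) holds for $|E-E_+|\le L^{-1/4}$, and $\kappa$ is bounded below there.

*(b)* Split $v=v_A+v_B$ according to species. The terms containing $t_{AB}$ cancel in

$$
(v_A-v_B,(H-E)v)=(v_A,(H-E)v_A)+(v_B,(E-H)v_B).
$$

Furthermore, with the sum taken over bonds,

$$
(v_A,Hv_A)\ge E_2\|v_A\|_2^2+t_{AA}\sum_{\{x,y\}}\big(|v_A(x)|-|v_A(y)|\big)^2 .
$$

The corresponding upper bound holds for $(v_B,Hv_B)$, with $E_1$ in place of $E_2$. These inequalities exclude spectrum from $(E_1,E_2)$. The endpoints belong to the spectrum because arbitrarily large pure regions occur.

Let $k=\lceil\ln L\rceil$. Except with probability $2N_ce^{-ck^d}$, every site of $Q_L$ is within distance $k$ of a site of each species. Join each site to a nearby $B$ site by a path of length at most $dk$. Each bond is used by at most $Ck^d$ paths. The Cauchy–Schwarz inequality then bounds the bond sum below by $ck^{-d-1}\|v_A\|_2^2$. The same argument applies to $v_B$.

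For large $L$ we conclude that $\|(H_{Q_L}-E)v\|_2\ge L^{-1/4}\|v\|_2$ whenever $E_1-L^{-1/4}\le E\le E_2+L^{-1/4}$. In this range both $E-V_B$ and $V_A-E$ exceed a positive constant, so $\kappa\ge c$. Fix one such $L$ and take $\Delta=L^{-1/4}$.

*(c)* We use a block-averaging argument of the kind familiar from weak-disorder Lifshitz tails [22]. Write

$$
(v,(\bar E-H)v)=\sum_{\{x,y\}}t_{s_xs_y}[v(x)-v(y)]^2-\sum_x\omega_xv(x)^2,\qquad
\omega_x=V_{s_x}+\sum_{y\sim x}t_{s_xs_y}-\bar E .
$$

The variables $\omega_x$ have mean zero, are $O(\lambda)$, and are independent at distances greater than two.

Tile the lattice with blocks of side $k=\lceil\lambda^{-2/(d+4)}\rceil$, and drop the bonds between blocks. In one block, let $v'$ be $v$ minus its mean, and let $\bar\omega$ be the mean of $\omega$. By the Poincaré inequality, the block contributes at least

$$
ck^{-2}\|v'\|_2^2-C\lambda\|v\|_2\|v'\|_2-|\bar\omega|\,\|v\|_2^2\ \ge\ -(|\bar\omega|+C\lambda^2k^2)\|v\|_2^2 .
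$$

For small $\lambda$ we have $C\lambda^2k^2\le\frac14\lambda^{1+\nu}$. Hoeffding's inequality, applied on each of $3^d$ sublattices, gives

$$
\mathbb P\big(|\bar\omega|>\tfrac14\lambda^{1+\nu}\big)\le Ce^{-c\lambda^{2\nu}k^d}.
$$

Here $\lambda^{2\nu}k^d$ grows as a positive power of $1/\lambda$.

With $L=\lceil\lambda^{-8}\rceil$, it follows that $H_{Q_L}\le\bar E+\frac12\lambda^{1+\nu}$ with the required probability. This gives Eq. (16). The condition $\kappa>e^{-L}$ holds by assumption. ∎

The off-diagonal phase diagram of Ref. [5] uses $d=3$, $V_A=-V_B\ge0$ and $(t_{AA},t_{BB},t_{AB})=\frac14(1.5,\,0.5,\,1)$. Since $t_{AB}^2\ne t_{AA}t_{BB}$, neither outer edge is exceptional. Both therefore carry localized states for every $V_A$, including the purely off-diagonal case $V_A=0$.

For these parameters, $E_1=0.75-V_A$ and $E_2=V_A-2.25$. The central gap opens exactly at $V_A=1.5$, and both of its edges are localized. For $V_A$ slightly below $1.5$, part (b) gives a localized interval inside the spectrum. The mobility gap thus opens before the spectral gap.

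Part (c) locates the localized region more quantitatively. For the additive choice $t_{AB}=(t_{AA}+t_{BB})/2$ of Ref. [5], one has

$$
\bar E=c_AE_A+c_BE_B,\qquad E_\alpha=V_\alpha+2d\,t_{\alpha\alpha}.
$$

Near this edge, $\kappa_A=t^2(E_B-E_A)+O(\lambda^2)$. When $|E_A-E_B|$ is of order $\lambda$, the spectrum extends beyond $\bar E$ by an amount of order $\lambda$. All but a fraction $O(\lambda^\nu)$ of this energy range is localized.

For equal hoppings, part (a) reduces to the band-edge localization of Refs. [13–15].

## IV. CONCLUSION

We have given a finite-cluster method for the binary alloy with diagonal and off-diagonal disorder. Each cluster bounds the exact typical density of states from above. Beyond a fixed cluster size, every certified energy is localized, and the certified energies exhaust the localized phase in measure faster than any power of that size. The criterion proves the existence of the localized band tails that earlier typical medium calculations found numerically.

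The results have three limits. First, $p_0$ and $L_0$ have not been optimized, and the cluster sizes they require are far beyond current simulations. Second, the theorems concern the criterion in Eq. (6); we do not prove convergence of the TMDCA iteration itself. Third, almost every energy that is never certified lies outside the dynamically localized phase, but we do not prove that such energies are metallic. Absolutely continuous spectrum has recently been announced for weak uniform diagonal disorder in $d\ge3$ [23]. Establishing it for the BEB alloy would supply the other side of the phase diagram.
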